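\documentclass[12pt]{article}
\usepackage[reqno]{amsmath}
\usepackage{amsthm,amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hZG}{\widehat{\Z\Gamma}}
\newcommand{\hZ}{\hat{Z}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ddet}{\mathrm{det}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{rem}{Remark}

\begin{document}
\title{$p$-adic determinants and $p$-adic $R$-torsion for arbitrary residually finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:1}
Let $p$ be a prime number and $\Gamma$ a countable residually finite group. The notation $\Gamma_n\to e$ stands for a sequence of normal subgroups of finite index such that each element other than $e$ belongs to only finitely many of them. For suitable $\Z\Gamma$-modules $M$, Deninger \cite{D2} studies the $p$-adic entropy
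\begin{equation}\label{eq:hp}
h_p=\lim_{n\to\infty}(\Gamma:\Gamma_n)^{-1}\log_p\chi(\Gamma_n,M),\qquad
\chi(\Gamma_n,M)=\prod_i|H_i(\Gamma_n,M)|^{(-1)^i},
\end{equation}
where $\log_p(p)=0$ and the limit is taken in $\Q_p$. His modules have a finite resolution by finitely generated free modules. They are \textit{$p$-adically expansive} of some exponent $n_0$, which means that $p^{n_0+1}M=p^{n_0}M$, and they satisfy $\varprojlim_iM_{p^i}=0$, where $M_{p^i}$ is the kernel of $p^i$. We will call such modules \textit{admissible}. Their Euler characteristics are defined by \cite[Theorem 2.1]{D2}.

The main result \cite[Theorem 4.1]{D2} says that $h_p$ exists and is equal to the $p$-adic $R$-torsion $\tau_p^\Gamma(M)$ under two further assumptions: $pM=M$, and the Whitehead group $\Wh^{\F_p}(\Gamma)=K_1(\F_p\Gamma)/\langle\F_p^\times\Gamma\rangle$ is torsion. The second one is inherited from the construction of the $p$-adic Fuglede--Kadison determinant in \cite{D1}. It fails already for $\Z\times\Z/l$ if $l\ne p$ is a prime, and for general torsion free groups it is an open case of the Farrell--Jones conjecture. Higher exponents were treated in \cite{D2} only for $\Gamma=\Z^N$, see also \cite{B}.

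We show that no assumption on the Whitehead group is needed. Let $\hZG$ be the $p$-adic completion of $\Z\Gamma$ and $c_0(\Gamma)=\hZG\otimes\Q$. For $f\in\GL_r(c_0(\Gamma))$ let $f^{(n)}$ be the induced automorphism of $\Q_p[\Gamma/\Gamma_n]^r$.

\begin{theorem}\label{t1}
Let $\Gamma$ be any countable residually finite group. For every $f\in\GL_r(\hZG)$ the limit
\begin{equation}\label{eq:det}
\log_p\ddet_\Gamma f:=\lim_{n\to\infty}(\Gamma:\Gamma_n)^{-1}\log_p\ddet_{\Q_p}f^{(n)}
\end{equation}
exists in $\Q_p$ and is the same for all sequences $\Gamma_n\to e$.
\end{theorem}

This defines a homomorphism $K_1(\hZG)\to\Q_p$ which vanishes on the image of $K_1(\Z\Gamma)$. By \cite[Theorem 3.2]{D2} it agrees with Deninger's determinant on $\GL_r(\hZG)$ wherever the latter is defined. If $\Gamma$ has no element of order $p$, we also obtain a convergent series for it in which no finite quotients occur, see \eqref{eq:series}.

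\begin{theorem}\label{t2}
Let $\Gamma$ be any countable residually finite group and $M$ an admissible $\Z\Gamma$-module. Assume one of the following:\\
a) $p^2M=pM$, for example $pM=M$.\\
b) The reduced class group $\tilde K_0(\Z\Gamma)$ is torsion.\\
c) $\Gamma$ satisfies the $K$-theoretic Farrell--Jones conjecture with coefficients in $\F_p$, $\Z_p$ and $\Q_p$.\\
Then $\tau_p^\Gamma(M)$ is defined, and for every sequence $\Gamma_n\to e$ the limit \eqref{eq:hp} exists and equals $\tau^\Gamma_p(M)$.
\end{theorem}

Part a) contains \cite[Theorem 4.1]{D2} and puts no condition on $\Gamma$. Part c) covers all exponents for the residually finite groups among the hyperbolic, CAT(0) and virtually solvable groups, see \cite{L2}. One would like to have the theorem for all $\Gamma$ and all exponents at once. We do not prove this for exponents $n_0\ge2$. By c), a counterexample would refute the Farrell--Jones conjecture.

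The proof of Theorem \ref{t1} does not compute any $K$-group. Its main point is an estimate, uniform in the finite quotient, for the coefficients of $\log f^{(n)}$ at long conjugacy classes of order divisible by $p$. This comes from a bound on the torsion in the periodic cyclic homology of a space of short loops, Theorem \ref{t4.1}.

The use of the periodicity operator to control traces on group rings goes back to Eckmann \cite{E}. The insight that chains of high dimension with short steps are homologically negligible in every group is due to OpenAI's proofs of the complex and the $\ell^1$-Bass conjectures \cite{O1}, \cite{O2}. Those proofs rest on averaging and archimedean estimates and do not bound denominators. Theorem \ref{t4.1} is an integral counterpart, which we prove by equivariant Morse theory. Our smoothing of paths is modelled on the embedding by exponentials of distance functions in \cite{BCG}, and related time averages occur in \cite{O2}. The index estimate is the one familiar from partial convexity and Riesz kernels \cite{S}, \cite{HL}.

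The paper is arranged as follows. In \S\,\ref{sec:2} a wreath product reduces the limit \eqref{eq:det} to the classes of order $p$. In \S\,\ref{sec:3} the coefficients of the logarithm at such classes are expressed through the Chern character. The geometric estimate occupies \S\,\ref{sec:4}. Theorem \ref{t1} is proved in \S\,\ref{sec:5} and Theorem \ref{t2} in \S\,\ref{sec:6}.

\section{Logarithms and wreath products}\label{sec:2}
For a subset $c$ of a group which is stable under conjugation and a matrix $a$ over the completed group algebra, let $\tr_c(a)$ be the sum of the coefficients of $\Tr\,a$ at the elements of $c$. We write $\Omega$ for the set of elements of order $p$ in the group at hand.

Let $G$ be finite and $u\in\GL_r(\Z_pG)$. Choose $k\ge1$ with $u^k\equiv1\bmod p$ and set $\log u=k^{-1}\log u^k$ and $L_c(u)=\tr_c(\log u)$. For every representation $\rho$ of $G$ over $\overline{\Q}_p$ we have
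\begin{equation}\label{eq:char}
\log_p\det\rho(u)=\sum_cL_c(u)\,\Tr\,\rho(c),
\end{equation}
where $c$ runs over the conjugacy classes. These equations determine the $L_c$ and show that they are homomorphisms. The regular representation gives
\begin{equation}\label{eq:reg}
L_e(u)=|G|^{-1}\log_p\ddet_{\Q_p}u .
\end{equation}
If $u'$ is the image of $u$ under a homomorphism $G\to G'$ and $c$ is the preimage of $c'\subset G'$, then $L_{c'}(u')=L_c(u)$.

Now let $\Gamma$ be arbitrary and $f\in\GL_r(\hZG)$. Let $H=\Gamma^p\rtimes\langle\sigma\rangle$, where $\sigma$ has order $p$ and permutes the factors cyclically. The conjugacy class $[\sigma]$ consists of the $h\in\Gamma^p\sigma$ with $h^p=e$. The completed $p$-th tensor power $\mathcal B$ of $M_r(\hZG)$ is a subring of $M_{r^p}(\widehat{\Z H})$. It has the topological basis $m_1\otimes\dots\otimes m_p$, where the $m_i$ are monomials $E_{jk}\gamma$. Let $s$ be the product of $\sigma$ with the permutation matrix for which conjugation by $s$ permutes the tensor factors cyclically. Set
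\[
\pi=p^{-1}\sum_{i=0}^{p-1}s^i,\qquad \Nm(y)=\sum_{i=0}^{p-1}s^iys^{-i}\quad\text{for }y\in\mathcal B .
\]
An element of $\mathcal B$ commuting with $s$ is a norm if its coefficients at the basis elements $m^{\otimes p}$ are divisible by $p$.

The continuous linear map $\Delta$ with $\Delta(m)=m^{\otimes p}$ on monomials is multiplicative. Hence $f'=1+\Delta(f-1)$ is a unit of $\mathcal B$ commuting with $s$. Since $a^p\equiv a\bmod p$ in $\Z_p$, the difference $f^{\otimes p}-f'$ is a norm. We may therefore choose $y\in\mathcal B$ with
\[
z:=f'^{-1}f^{\otimes p}=1+\Nm(y).
\]
From $p\pi x\pi=\Nm(x)\pi$ one sees that $w=1+py\pi$ lies in $\GL_{r^p}(\widehat{\Z H})$, with inverse $1-pyz^{-1}\pi$. Let $\zeta$ be a primitive $p$-th root of unity and $\eta$ the character of $H/\Gamma^p$ with $\eta(\sigma)=\zeta$. Applying $h\mapsto\eta(h)h$ to $w$ gives a matrix $w_\zeta\equiv w\bmod(\zeta-1)$. Thus we can define
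\[
\Theta(f)=\frac{p}{\zeta-1}\,\tr_{[\sigma]}\log(w^{-1}w_\zeta).
\]
For finite groups, part a) below identifies $\Theta/p$ with the coefficient at $e$ of the logarithm of Oliver and Taylor \cite{Ol}.

\begin{prop}\label{t2.1}
a) If $\Gamma$ is finite, then $(p-1)L_e(f)=\Theta(f)+L_\Omega(f)$.\\
b) If $\Gamma_n\to e$, then $\Theta(f^{(n)})\to\Theta(f)$.
\end{prop}

\begin{proof}
a) For a representation $\rho$ of $H$ we have $\rho(w_\zeta)=(\eta\rho)(w)$. Hence \eqref{eq:char} gives $\Theta(f)=pL_{[\sigma]}(w)$. Moreover $\det\rho(w)=\det\rho(1+p\pi y\pi)$ is the determinant of $\rho(z)$ on the image of $\rho(\pi)$. As $f^{\otimes p}$ and $f'$ commute with $\pi$, it follows that
\[
pL_{[\sigma]}(w)=p\,\tr_{[\sigma]}(\pi\log f^{\otimes p}-\pi\log f')=\tr_{[\sigma]}(s\log f^{\otimes p})-\tr_{[\sigma]}(s\log f').
\]
Put $a=\log f$. Then $\log f'=\Delta(a)$, and $\log f^{\otimes p}$ is the sum of the $p$ tensors $1\otimes\dots\otimes a\otimes\dots\otimes1$. Checking on monomials, we find
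\[
\tr_{[\sigma]}\big(s(1\otimes\dots\otimes a\otimes\dots\otimes1)\big)=\tr_e(a),\qquad
\tr_{[\sigma]}(s\Delta(a))=\tr_e(a)+\tr_\Omega(a).
\]
This proves a). In particular $\Theta(f)$ does not depend on $y$ for finite $\Gamma$.

b) We compute $\Theta(f^{(n)})$ with the image of $y$. The coefficients of $\log(w^{-1}w_\zeta)$ tend to zero. The image of a given $h\in\Gamma^p\sigma$ in $H/\Gamma_n^p$ is conjugate to $\sigma$ if and only if $h^p\in\Gamma_n^p$, and for large $n$ this means $h^p=e$. The assertion follows.
\end{proof}

\section{The Chern character of a unit}\label{sec:3}
Let $G$ be finite and let $C_n$ be the normalized Hochschild chains of $\Z_pG$. They have a basis of tuples $(g_0,\dots,g_n)$ with $g_i\ne e$ for $i\ge1$. The product $P=\prod_nC_n$ is a $\Z/2$-graded complex whose differential $\partial=\mathsf b+\mathsf B$ is the sum of the operators of Hochschild and Connes. It splits into subcomplexes $P_c$ according to the conjugacy class $c$ of $g_0\cdots g_n$. For $x\in P\otimes\Q$ let $v(x)$ be the least $p$-adic valuation of its coefficients, and let $x_0$ be its component of degree zero. For $u\in\GL_r(\Z_pG)$ the Chern character is the odd cycle
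\[
\ch(u)=\sum_{m\ge0}(-1)^mm!\,\Tr\big((u^{-1}\otimes u)^{\otimes(m+1)}\big),
\]
where $\Tr$ is the generalized trace, cf.\ \cite[\S\,8.4]{Lo}. Let $\ch_c(u)$ be its component in $P_c$.

\begin{lemma}\label{t3.1}
Assume that the elements of the conjugacy class $c$ have order divisible by $p$. Then there is a bounded linear form $\psi$ on the odd part of $P_c\otimes\Q$ such that
\[
\psi(\partial y)=\tr_c(y_0)\quad\text{for all even }y,\qquad
\psi(\ch_c(u))=L_c(u)\quad\text{for all }u .
\]
\end{lemma}

\begin{proof}
First let $G=\langle\sigma\rangle$ have order $p$ and $c=\{\sigma\}$. By Goodwillie's theorem \cite[Theorem 4.1.10]{Lo}, the action of a derivation on cyclic homology composed with the periodicity operator is zero. The derivation $\sigma^j\mapsto j\sigma^j$ of $\F_pG$ acts as the identity on the $\sigma$-component. Hence the periodicity operator vanishes on this component of $HC_*(\F_pG)$, and dually on cohomology.

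Cyclic cochains of degree $n$ are the linear forms on the part of $P_c$ of that parity which vanish in degrees $>n$. Starting from $\phi_0=\tr_c$, we can therefore find inductively $\Z_p$-valued cocycles $\phi_m$ of degree $2m$ and $\Z_p$-valued cochains $\psi_m$ of degree $2m+1$ with $\phi_m=\psi_m\partial+p\phi_{m+1}$. Then $\psi=\sum_mp^m\psi_m$ satisfies $\psi\partial=\phi_0$.

In general take $g\in c$ with centralizer $Z$. Consider the chain map induced by $\Z_pG\to M_{(G:\langle g\rangle)}(\Z_p\langle g\rangle)$ and the generalized trace. Follow it by the projection to the $g$-component and by the map induced by $g\mapsto\sigma$. This pulls $\tr_\sigma$ back to $(Z:\langle g\rangle)\tr_c$. Pulling back the form above and dividing by the index gives $\psi$ with the first property.

The ring $\Z[t^{\pm1}]$ has no Hochschild homology in degrees $\ge2$, and $\ch(t^k)-k\,\ch(t)$ has trivial class in $HH_1$. Solving degree by degree, we can write this cycle as $\partial y$ with $y_0=0$. Substituting $u$ for $t$ gives $\psi(\ch_c(u^k))=k\psi(\ch_c(u))$. The formula for $\ch$ shows that $\ch(1+a)=\partial(\Tr\,a)+O(\|a\|^2)$ for small $a$. Now choose $k$ with $u^k\equiv1\bmod p^2$. Then $u^{kp^j}=1+kp^j\log u+O(p^{2j})$, and hence
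\[
kp^j\psi(\ch_c(u))=kp^jL_c(u)+O(p^{2j}).
\]
Letting $j\to\infty$ gives the second property.
\end{proof}

\section{Cyclic homology of short loops}\label{sec:4}
Let $G$ be a finite group with a symmetric generating set $S$ containing $e$, and let $|\cdot|$ be the word length. We use the metric $|x^{-1}y|$ on $G$ and write $|c|$ for the least length in a conjugacy class $c$. We say that $(G,S)$ has \textit{type $(q,N,R)$} if $|S|\le q$ and if there is a normal subgroup $K$ of index at most $N$ whose non-trivial elements have length $>R$. The length of a tuple is $\sum|g_i|$. The tuples of length at most $\ell$ span a subcomplex $P_{c,\ell}\subset P_c$ of finite rank, which lives in degrees $\le\ell$.

\begin{theorem}\label{t4.1}
Given $p$, $q\ge2$ and $\varepsilon>0$ there is a number $R$, and for each $N$ a constant $C\ge0$, with the following property. If $(G,S)$ has type $(q,N,R)$ and $|c|>R$, then for every $\ell$ the complex $P_{c,\ell}\otimes\Q$ has a contraction $h$ with $v(hx)\ge v(x)-\varepsilon\ell-C$ for all $x$.
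\end{theorem}

The proof takes up this section. It involves positive integers $a_1$ and $b$ which will be chosen at the end in terms of $p,q,\varepsilon$, and we set $R=500\,b\,p^{a_1}$. We may assume that $\ell>R$, since otherwise the complex is zero. Let $T=p^\alpha$ be the power of $p$ with $\ell\le bT<p\ell$. Then $\alpha>a_1$.

\medskip\noindent\textbf{Equivariant cohomology.}
Fix $g\in c$ with centralizer $Z$. Let $Y$ be the compact space, in the $L^1$-topology, of right continuous step functions $\gamma:\R\to G$ with $\gamma(t+T)=g\gamma(t)$ whose variation over a period is at most $\ell$. The compact Lie group $\hZ=(Z\times\R)/\langle(g,T)\rangle$ acts by $((z,\tau)\gamma)(t)=z\gamma(t-\tau)$. The projection $\lambda:\hZ\to\R/T\Z$ has kernel $Z$, which acts freely. Let $\xi$ be the first Chern class of $\lambda$.

The tuples with product in $c$ and length $\le\ell$ form a cyclic set. Its realization consists of finite configurations on the circle with labels in $G$, where labels multiply when points collide and labels $e$ are deleted. The circle acts by rotation. Recording the jumps of $\gamma$ identifies $Y/Z$ with this realization. The cyclic homology of a cyclic set is the circle equivariant homology of its realization \cite[Theorem 7.2.3]{Lo}. So the homology of $P_{c,\ell}$ is $H_j^{\hZ}(Y;\Z_p)$ for large $j$ of either parity.

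By the Gysin sequence, multiplication by $\xi$ is bijective on $H^*_{\hZ}(Y;\Z_p)$ in large degrees. Hence a relation $p^k\xi^m=0$ implies that $p^k$ annihilates the homology of $P_{c,\ell}$. By the theory of elementary divisors, $P_{c,\ell}$ is then a sum of complexes $p^i:\Z_p\to\Z_p$ with $i\le k$, and there is a contraction with $v(hx)\ge v(x)-k$.

Set $Z'=Z\cap K$ and let $J\subset\hZ$ be the image of $Z'\times\R$. Its index is at most $N$. For a $J$-space $X$ let $\ex(X)$ be the infimum of the integers $k\ge0$ such that $p^k\xi^m=0$ in $H^*_J(X;\Z_p)$ for some $m$. By the transfer it suffices to prove
\begin{equation}\label{eq:goal}
\ex(Y)\le\varepsilon\ell+O(1).
\end{equation}
Here and below, implied constants depend only on $p,q,\varepsilon,N$. Note that $\ex(X)\le\ex(X')$ if there is a $J$-map $X\to X'$.

For a power $d$ of $p$ let $X^{[d]}$ be the set of points whose stabilizer $J_x$ satisfies $T/d\in\lambda(J_x)$. We write $\dim_JX<\nu$ if $X$ is $J$-homotopy equivalent to a finite $J$-CW complex with cells $J/H\times D^j$, $j<\nu$.

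\begin{lemma}\label{t4.2}
If $\dim_JX<\nu$, then $\ex(X)\le\ex(X^{[d]})+\nu\,v(d)$.
\end{lemma}

\begin{proof}
We may assume that $X$ is such a complex. For a cell outside the subcomplex $X^{[d]}$, the group $\lambda(H)$ is finite of order not divisible by $d$. Hence $d\xi=0$ in $H^2(BH;\Z_p)$. The skeleton filtration shows that $(d\xi)^\nu$ annihilates $H_J^*(X,X^{[d]};\Z_p)$. If $p^k\xi^m$ vanishes on $X^{[d]}$, it lifts to this group, and so $d^\nu p^k\xi^{m+\nu}=0$ on $X$.
\end{proof}

\noindent\textbf{Smoothing of paths.}
Put $\kappa=\log(2q)$. For a step function $\gamma$ defined on $[t,t+1]$ and $z\in G$ set
\[
E_\gamma(t,z)=\int_t^{t+1}|\gamma(t')^{-1}z|\,dt' .
\]
Let $F_\gamma(t)$ be the unit vector in the Euclidean space $\R^G$ which is a positive multiple of $\exp(-\kappa E_\gamma(t,\cdot))$. We have $F_{k\gamma}=kF_\gamma$ for $k\in G$.

The intervals $[j/b,(j+1)/b)$ are called cells. A \textit{grid path} of duration $n$ is a step function $\gamma:[0,n+1)\to G$ together with an integer $m_I\ge1$ for each cell $I$ in its domain, such that $\gamma$ is constant on each of the $m_I$ equal half-open parts of $I$. For $0\le i<n$ let $w_i$ be the variation of $\gamma$ on $[i,i+2)$ plus the sum of the $m_I$ with $I\subset[i,i+2)$. Set
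\[
\omega(\gamma)=(bn)^{-1}\sum_iw_i>0 .
\]
A grid path is determined by $\gamma(0)$ and a word of length at most $\sum w_i$ in $q+2$ letters: for each part write one of two markers, according to whether it begins a cell, and then a shortest word for the jump at its left end. Therefore the grid paths with $\omega\le24$ fall into at most $N(q+2)^{24bn}$ orbits under $K$. We write $\|x\|_n^2=n^{-1}\int_0^n|x(t)|^2dt$ and $\kappa'=48\kappa+4$.

\begin{lemma}\label{t4.3}
Let $\gamma$ be a grid path of duration $n$ with $\omega(\gamma)\le24$.\\
a) If all conjugates of $k\in G$ have length $>R$, then $\|kF_\gamma-F_\gamma\|_n\ge0.9$.\\
b) For $z\in G$ extend $F_\gamma|_{[0,n)}$ to a function $y$ on $\R$ with $y(t+n)=zy(t)$. Then $\|y(\cdot+\theta)-y\|_n^2\le\kappa'b|\theta|$ for all $\theta\in\R$.
\end{lemma}

\begin{proof}
a) At least half of the $i$ have $w_i\le48b$. For such $i$ let $t\in[i,i+1)$ and $x=\gamma(t)$. Then $E_\gamma(t,z)$ differs from $|x^{-1}z|$ by at most $48b$. If $j=|x^{-1}z|\ge192b$, it follows that
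\[
F_\gamma(t)(z)^2\le\exp(-2\kappa(j-96b))\le(2q)^{-j}.
\]
So the part of $F_\gamma(t)$ outside the ball of radius $192b+10$ around $x$ has norm at most $2^{-5}$. This ball is disjoint from its translate by $k$. Hence $\langle F_\gamma(t),kF_\gamma(t)\rangle\le1/16$, and $\|kF_\gamma-F_\gamma\|_n^2\ge15/16$.

b) On $[i,i+1)$ we have $|\partial_tE_\gamma|\le w_i$ and hence $|\partial_tF_\gamma|\le\kappa w_i$. Including the jump at $n$, the variation of $y$ on an interval of length $n$ is at most $24\kappa bn+2$. Since $|y|=1$, we get $\|y(\cdot+\theta)-y\|_n^2\le2n^{-1}|\theta|(24\kappa bn+2)$.
\end{proof}

Let $\Hh$ be the space of trigonometric polynomials $x:\R\to\R^G$ with $x(t+T)=gx(t)$ whose frequencies lie below some large bound. With the norm $\|\cdot\|_T$ it is a finite dimensional orthogonal representation of $\hZ$. None of our estimates will depend on the frequency bound.

Let $N_0\le N$ be the order of $g$ modulo $K$ and $N_1$ its prime-to-$p$ part. Then $J/Z'=\R/N_0T\Z$. For $d>1$, a closed subgroup of this circle has $T/d$ in its image modulo $T$ if and only if it contains $N_1T/d$. Thus $\Hh^{[d]}$ is the union of the linear subspaces
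\[
\Hh_k=\{x\in\Hh\mid x(t+N_1T/d)=kx(t)\},\qquad k\in Z' .
\]
A point lying in two of them is fixed by a non-trivial element of $K$. Since $N_1$ is prime to $d$, there is for each $k$ some $z\in Z$ with $x(t+T/d)=zx(t)$ on $\Hh_k$. For $d=1$ we use the single subspace $\Hh$ and $z=g$.

Let $d$ divide $T$ and put $n=T/d$. For $\beta>0$, $\tau\in\R$ and a grid path $\gamma$ of duration $n$ set
\[
D_{\tau,\gamma}(x)=\|x(\tau+\cdot)-F_\gamma\|_n^2+\beta\omega(\gamma).
\]
For $W\le24$ define the compact $J$-space
\[
A_d(\beta,W,\rho)=\{x\in\Hh^{[d]}\mid D_{\tau,\gamma}(x)\le\rho\text{ for some }\tau,\gamma\text{ with }\omega(\gamma)\le W\}.
\]

\begin{lemma}\label{t4.4}
If the frequency bound is large enough, there is a $J$-map $Y\to A_1(1/b,6,100q^4/b)$.
\end{lemma}

\begin{proof}
Let $\gamma\in Y$. For each cell $I\subset[0,T+1)$ let $m_I-1$ be the variation of $\gamma$ on $I$. On each of the $m_I$ parts of $I$ replace $\gamma$ by its value at a uniformly distributed point of that part, all choices being independent. This gives a random grid path $\gamma'$ of duration $T$. Sampling does not increase the variation, so $\sum w_i\le2bT+4\ell$ and $\omega(\gamma')\le6$.

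Fix $t,z$ and let $\delta(z)=E_{\gamma'}(t,z)-E_\gamma(t,z)$. A cell $I$ contributes at most $(m_I-1)/(bm_I)\le1/b$ to $\delta(z)$ in absolute value. The contributions are independent. At most $b$ cells are contained in $[t,t+1]$, and their contributions have mean zero. At most two other cells contribute. Hence $|\delta(z)|\le2$ and $\mathbb E\,\delta(z)^2\le b/b^2+4/b^2\le5/b$.

The vector $F_{\gamma'}(t)$ is the normalization of $\exp(-\kappa\delta)F_\gamma(t)$. Therefore
\[
|F_{\gamma'}(t)-F_\gamma(t)|\le2\,|(\exp(-\kappa\delta)-1)F_\gamma(t)|\le4q^2\,|\delta F_\gamma(t)| .
\]
Squaring, taking expectations and integrating over $t$, we find some $\gamma'$ with $\|F_{\gamma'}-F_\gamma\|_T^2\le80q^4/b$.

The map $\gamma\mapsto F_\gamma$ into $L^2$ is continuous and equivariant. Compose it with the orthogonal projection to $\Hh$. As $Y$ is compact, this changes it uniformly as little as we please if the frequency bound is large.
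\end{proof}

\noindent\textbf{Reduction of the dimension.}
The next proposition is the heart of the argument.

\begin{prop}\label{t4.5}
Let $0<\rho<\rho'\le1/32$ and set
\[
\mu=TN(q+2)^{24bn},\qquad\theta=(\sqrt{\rho\rho'}-\rho)^2/(\kappa'b).
\]
There is a $J$-space $U$ with $A_d(\beta,W,\rho)\subset U\subset A_d(\beta,W,\rho')$ and $\dim_JU<\nu$, where
\[
\nu\le56+36\,\frac{\log(\mu/\theta)}{\log(\rho'/\rho)} .
\]
\end{prop}

\begin{proof}
Only grid paths with $\omega\le W$ are considered, and we drop $d,\beta,W$ from the notation. By Lemma \ref{t4.3} a), for given $x$ and $\tau$ at most one path in each $K$-orbit has $D_{\tau,\gamma}(x)<1/8$, since $2/\sqrt8<0.9$. This has two consequences. First, for every $x$ the set of $(\tau,\gamma)$ with $0\le\tau\le T$ and $D_{\tau,\gamma}(x)<1/8$ has measure at most $\mu$. Second, let $V\subset\Hh^{[d]}$ be the open subset where some $D_{\tau,\gamma}$ is $<1/8$. Then no point of $V$ is fixed by a non-trivial element of $K$. So $V$ is a disjoint union of open subsets of the $\Hh_k$ and hence a flat $J$-manifold.

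On $\Hh_k$ the map $x\mapsto x(\tau+\cdot)|_{[0,n)}$ is a linear isometry. Thus each $D=D_{\tau,\gamma}$ is positive, has Hessian $2\,\mathrm{id}$ and satisfies $|\nabla D|^2\le4D$. Put
\[
m=3+\Big\lfloor\frac{2\log(\mu/\theta)}{\log(\rho'/\rho)}\Big\rfloor,\qquad\nu=18m+2,\qquad\varphi(D)=(D^{-1}-8)_+^m,
\]
and define a $C^2$-function on $V$ by
\[
\Psi(x)=\int_0^T\sum_\gamma\varphi(D_{\tau,\gamma}(x))\,d\tau .
\]
The sum is $T$-periodic in $\tau$, and $\Psi$ is $J$-invariant.

Consider a term with $X=D^{-1}-8>0$. Since $\varphi''\ge0$, the trace of its Hessian on any $\nu$-dimensional tangent subspace is at most
\begin{align*}
2\nu\varphi'(D)+4D\varphi''(D)&=2m(X+8)^2X^{m-2}\big(16(m-1)-16mX\big)\\
&\le32m^2(X+8)^2X^{m-2}(1-X)\le32m^2(5^m-X^m).
\end{align*}
For the last step note that $(X+8)^2X^{m-2}(1-X)$ is at most $-X^m$ for $X\ge2$, and at most $81\le5^m-2^m$ for $X\le2$. Hence the trace of the Hessian of $\Psi$ on any such subspace is at most $32m^2(5^m\mu-\Psi)$. It is negative wherever
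\[
\Psi\ge L:=\mu(1/\rho'-8)^m .
\]

Outside $A(\rho')$ we have $\Psi\le L$. Let $x\in A(\rho)$ with $D_{\tau,\gamma}(x)\le\rho$ and set $\rho''=\sqrt{\rho\rho'}$. Apply Lemma \ref{t4.3} b) with the element $z$ for which $x(t+n)=zx(t)$. It shows that moving $\tau$ by at most $\theta$ changes $\|x(\tau+\cdot)-F_\gamma\|_n$ by at most $\rho''-\rho$. Since this norm is $<1/4$, the value of $D$ stays $\le\rho''$. By the choice of $m$ we obtain
\[
\Psi(x)\ge L':=\theta(1/\rho''-8)^m\ge\theta(\rho'/\rho)^{m/2}(1/\rho'-8)^m>L .
\]

Smooth invariant functions with non-degenerate critical orbits are dense \cite{Wa}. Choose such a function $\Psi'$ which is sufficiently $C^2$-close to $\Psi$, and a regular value $L''$ near $(L+L')/2$. Then $U=\{\Psi'\ge L''\}$ is a compact manifold with boundary lying between $A(\rho)$ and $A(\rho')$. At each critical point in $U$ the Hessian of $-\Psi'$ has positive trace on all $\nu$-dimensional subspaces, so its index is $<\nu$. By equivariant Morse theory \cite{Wa}, $U$ is built up to $J$-homotopy by attaching finitely many spaces $J\times_HD(V^-)$, where $D(V^-)$ is the unit disc in a representation of $H$ of dimension $<\nu$. Triangulating these discs equivariantly \cite{I} gives $\dim_JU<\nu$.
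\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.1}]
We take $b>12800q^4$. By Lemma \ref{t4.4} and Proposition \ref{t4.5}, the space $Y$ maps to a space $U_0\subset A_1(1/b,6,1/128)$ with $\dim_JU_0<\nu_0$. For $a_1\le a\le\alpha$ set
\[
\rho_a=\frac{a}{32(a+1)}\in\Big[\frac1{64},\frac1{32}\Big),\qquad A^a(\rho)=A_{p^a}(1/768,24,\rho),
\]
and choose $U_a$ with $A^a(\rho_a)\subset U_a\subset A^a(\rho_{a+1})$ and $\dim_JU_a<\nu_a$. We have $\log(\rho_{a+1}/\rho_a)\ge(a+1)^{-2}$ and $\alpha=O(\log\ell)$. With $C_1=864\,p\log(q+2)$ the proposition therefore gives
\[
\nu_0\le\frac{C_1\ell}{\log(b/(12800q^4))}+O(\log\ell),\qquad
\nu_a\le(a+1)^2\big(C_1\ell p^{-a}+O(\log\ell)\big).
\]

If $n'$ divides $n$, a grid path of duration $n$ restricts to $n/n'$ grid paths of duration $n'$, and $D_{\tau,\gamma}(x)$ is the mean of the corresponding values of $D$. One of these values is at most the mean. For $\beta=1/768$, the inequality $D\le1/32$ forces $\omega\le24$. Since $1/128+6/768=1/64$, we conclude that
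\[
U_0^{[p^{a_1}]}\subset A^{a_1}(\rho_{a_1})\subset U_{a_1},\qquad
U_a^{[p^{a+1}]}\subset A^{a+1}(\rho_{a+1})\subset U_{a+1}\quad(a_1\le a<\alpha).
\]

Let $a_2$ be minimal with $p^{a_2}\ge4\kappa'bN$. We claim that $U_\alpha^{[p^{\alpha+a_2}]}$ is empty. For $x\in U_\alpha$ there are $\tau$ and a function $y$ as in Lemma \ref{t4.3} b), with $n=1$, such that $\|x(\tau+\cdot)-y\|_1<0.18$ and such that $x$ and $y$ have the same twisted periodicity. If $x(t+\theta)=kx(t)$ with $k\in G$ and $\kappa'b|\theta|\le1/4$, then
\[
\|ky-y\|_1\le0.18+0.18+0.5<0.9 .
\]
So $k$ has a conjugate of length $\le R$ by Lemma \ref{t4.3} a). A point of $U_\alpha^{[p^{\alpha+a_2}]}$ satisfies such a relation with $\theta=N_1p^{-a_2}$ and $k\in K$. It follows that $k=e$, so $x$ has period $\theta$. Reducing $T$ modulo $\theta$ gives $x(t+\theta')=gx(t)$ with $0\le\theta'<\theta$. This contradicts $|c|>R$ and proves the claim.

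Repeated use of Lemma \ref{t4.2} now yields
\begin{align*}
\ex(Y)&\le a_1\nu_0+\sum_{a=a_1}^{\alpha-1}(a+1)\nu_a+(\alpha+a_2)\nu_\alpha\\
&\le C_1\ell\Big(\frac{a_1}{\log(b/(12800q^4))}+\sum_{a\ge a_1}(a+1)^3p^{-a}\Big)+O(\log^5\ell),
\end{align*}
where we used $\ell p^{-\alpha}\le b$ for the last term. Choose first $a_1$ and then $b$ so large that the coefficient of $\ell$ is at most $\varepsilon/2$. This gives \eqref{eq:goal}.
\end{proof}

\section{The $p$-adic determinant}\label{sec:5}
We can now bound the coefficients of the logarithm uniformly in the finite group.

\begin{theorem}\label{t5.1}
Given $p$ and $q\ge2$ there is a number $R$, and for each $N$ a constant $C'$, with the following property. Let $(G,S)$ have type $(q,N,R)$ and let $u\in\GL_r(\Z_pG)$ be such that $u$ and the reduction of $u^{-1}$ modulo $p$ are supported in $S$. If $|c|>R$ and the elements of $c$ have order divisible by $p$, then
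\[
v(L_c(u))\ge\frac{|c|}{8p}-C' .
\]
\end{theorem}

\begin{proof}
Choose $u'$ supported in $S$ with $uu'=1-pa$. Then $a$ is supported in $S^2$, and the series $u^{-1}=u'\sum p^ja^j$ shows that the coefficient of $u^{-1}$ at $g$ has valuation at least $(|g|-1)/2$. So the coefficient of $\ch(u)$ at a tuple of degree $2m+1$ and length $\ell$ has valuation at least $\ell/2-(m+1)$. It also has valuation at least $v(m!)\ge(m+1)/p-1$. Set $\delta=1/(4p)$ and $x=p\,\ch_c(u)$. Distinguishing whether or not $m+1\le\ell/4$, we see that the coefficients of $x$ at tuples of length $\ell$ have valuation at least $\delta\ell$.

Take $R$ and $C$ from Theorem \ref{t4.1} for $\varepsilon=\delta/6$. Put $\ell_j=2^j|c|$ and $k_j=\varepsilon\ell_j+C$. Let $h_j$ be the contraction of $P_{c,\ell_j}\otimes\Q$, and let $x^j$ be the part of $x$ of length $\le\ell_j$. We construct even chains $y^j\in P_{c,\ell_j}\otimes\Q$ for $j\ge1$ such that
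\[
r_j=x-\partial(y^1+\dots+y^j)\quad\text{satisfies}\quad v(r_j)\ge\delta\ell_j-k_j .
\]
This holds for $r_0=x$. Given $r_{j-1}$, the chain $r'=r_{j-1}-(x-x^j)$ lies in $P_{c,\ell_j}\otimes\Q$. We have $v(r')\ge\delta\ell_{j-1}-k_{j-1}$, and $\partial r'=-\partial(x-x^j)$ has valuation at least $\delta\ell_j$. Set $y^j=h_jr'$. Then $r_j=(x-x^j)+h_j\partial r'$ satisfies the required bound, and
\[
v(y^j)\ge\delta\ell_{j-1}-k_{j-1}-k_j=\tfrac12\delta\ell_{j-1}-2C .
\]
Since $v(r_j)\to\infty$ and the form $\psi$ of Lemma \ref{t3.1} is bounded, we obtain
\[
pL_c(u)=\psi(x)=\sum_{j\ge1}\tr_c(y^j_0).
\]
The assertion follows with $C'=2C+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
By \eqref{eq:reg} and Proposition \ref{t2.1} it suffices to show that $L_\Omega(f^{(n)})$ converges. Independence of the sequence then follows by interlacing two sequences.

Write $f=uf_1$, where $u\in M_r(\Z\Gamma)$ is congruent to $f$ and $f_1\equiv1\bmod p$. The coefficients of $\log f_1$ tend to zero, so $L_\Omega(f_1^{(n)})\to\tr_\Omega(\log f_1)$. It remains to treat $u$. Let $S\ni e$ be a finite symmetric set containing the supports of $u$ and of $u^{-1}\bmod p$, and let $q=\max(2,|S|)$. The numbers $L_\Omega(u^{(n)})$ do not change if we replace $\Gamma$ by $\langle S\rangle$ and $\Gamma_n$ by $\Gamma_n\cap\langle S\rangle$. So we assume that $S$ generates $\Gamma$.

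Take $R$ from Theorem \ref{t5.1}. Fix a normal subgroup $\Lambda$ of finite index $N$ without non-trivial elements of length $\le R$. Given $\ell\ge R$, let $n$ and $n'$ be so large that $\Gamma_n$ and $\Gamma_{n'}$ contain no non-trivial element of length $\le p\ell$. The group $G=\Gamma/(\Lambda\cap\Gamma_n\cap\Gamma_{n'})$ with the image of $S$ has type $(q,N,R)$. If $\bar u$ is the image of $u$, then
\[
L_\Omega(u^{(n)})-L_\Omega(u^{(n')})=\sum_c\pm L_c(\bar u),
\]
where $c$ runs over the classes of $G$ which have order $p$ in exactly one of the groups $\Gamma/\Gamma_n$ and $\Gamma/\Gamma_{n'}$. Their orders in $G$ are divisible by $p$. An element of $\Gamma$ of length $\le\ell$ has order $p$ in either quotient if and only if it has order $p$ in $\Gamma$. Hence all these classes satisfy $|c|>\ell$. By Theorem \ref{t5.1} the sum has valuation at least $\ell/(8p)-C'$, so the sequence is Cauchy.
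\end{proof}

\begin{rem}
If $\Gamma$ has no element of order $p$, then every class of $G$ which has order $p$ in $\Gamma/\Gamma_n$ satisfies $|c|>\ell$. Thus $L_\Omega(f^{(n)})\to0$, and with $w$ as in \S\,\ref{sec:2} we get
\begin{equation}\label{eq:series}
\log_p\ddet_\Gamma f=\frac{p}{(p-1)(\zeta-1)}\,\tr_{[\sigma]}\log(w^{-1}w_\zeta).
\end{equation}
\end{rem}

\section{$p$-adic $R$-torsion}\label{sec:6}
Let $\mathcal K\subset K_1(c_0(\Gamma))$ be the subgroup of classes for which the limit \eqref{eq:det} exists for all $\Gamma_n\to e$. The limit defines a homomorphism $\log_p\ddet_\Gamma:\mathcal K\to\Q_p$. A class belongs to $\mathcal K$ if a non-zero multiple does, and by Theorem \ref{t1} the image of $K_1(\hZG)$ lies in $\mathcal K$.

Let $M$ be admissible of exponent $n_0$, with a finite based free resolution $F_\bullet$. We use the following facts from \cite{D2}. The $p$-adic completion $\hat F_\bullet$ is a resolution of $M/p^{n_0}M$ (Corollary 1.3 and Theorem 1.4 there). Hence $\hat F_\bullet\otimes\Q$ is acyclic, and its torsion is represented by a matrix $f\in\GL_r(c_0(\Gamma))$. For $n_0=0$ one can take $f\in\GL_r(\hZG)$. Finally
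\[
\ddet_{\Q_p}f^{(n)}=\pm\chi(\Gamma_n,M).
\]
This is shown in the proofs of Theorems 4.1 and 4.3 there, by an argument which makes no use of the additional assumptions on $\Gamma$. If $[f]\in\mathcal K$, we define as in \cite{D2}
\[
\tau_p^\Gamma(M)=\log_p\ddet_\Gamma f .
\]
This number then equals $h_p$ and in particular does not depend on the resolution. So Theorem \ref{t2} amounts to the assertion that $[f]\in\mathcal K$, and for $pM=M$ it is already proved. For exponent one we need a lemma.

\begin{lemma}\label{t6.1}
Let $E$ be an $\F_p\Gamma$-module such that $\F_p\otimes^L_\Z E$ is a perfect complex over $\F_p\Gamma$. Then $E$ has a finite resolution by finitely generated projective $\F_p\Gamma$-modules.
\end{lemma}

\begin{proof}
For an $\F_p$-vector space $V$ let $Q(V)$ be the kernel of $\Z[V]\to V$. Reduction modulo $p$ gives an exact sequence of functors
\[
0\longrightarrow V\longrightarrow Q(V)/p\longrightarrow\F_p[V]\longrightarrow V\longrightarrow0 .
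\]
It defines a class $\eta\in\mathrm{Ext}^2(I,I)$, where $I$ is the identity functor on finite dimensional spaces. By \cite{FLS} the algebra $\mathrm{Ext}^*(I,I)$ is commutative and generated by classes of degrees $2p^i$, $i\ge0$, whose $p$-th powers vanish. Thus $\eta^p=0$.

Extending functors by filtered colimits and evaluating them on $E$ is an exact functor to $\F_p\Gamma$-modules. We obtain a morphism $\eta_E:E\to E[2]$ in the derived category with $\eta_E^p=0$. Its cone is a shift of $\F_p\otimes^L_\Z E$ and hence perfect. By the octahedral axiom the cone of $\eta_E^p$ is perfect as well, and it contains a shift of $E$ as a direct summand.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
a) Let $E=M/pM$. Since $\hat F_\bullet$ is a $\Z$-flat resolution of $E$, the complex $\F_p\otimes_\Z^LE\simeq F_\bullet/p$ is perfect and Lemma \ref{t6.1} applies. Consider the localization sequence \cite[V.7]{We}
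\[
K_1(\hZG)\longrightarrow K_1(c_0(\Gamma))\longrightarrow K_0(\mathcal T),
\]
where $\mathcal T$ is the category of $p$-power torsion $\hZG$-modules having a finite resolution by finitely generated projective modules. The class $[f]$ maps to $\pm[E]$. By the lemma, $[E]$ is an alternating sum of classes of finitely generated projective $\F_p\Gamma$-modules. Idempotents lift from $\F_p\Gamma$ to $\hZG$, so each of these modules is the cokernel of $p\epsilon+1-\epsilon$ for an idempotent matrix $\epsilon$ over $\hZG$. On finite quotients the determinant of such a matrix is a power of $p$, so its class lies in $\mathcal K$. Exactness and Theorem \ref{t1} give $[f]\in\mathcal K$.

For b) and c) we show that $\mathcal K=K_1(c_0(\Gamma))$. For $A=\Z\Gamma$ or $A=\Z_p\Gamma$ there is Karoubi's exact sequence \cite[V.7.5]{We}
\[
K_1(A[1/p])\oplus K_1(\hZG)\to K_1(c_0(\Gamma))\to K_0(A)\to K_0(A[1/p])\oplus K_0(\hZG).
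\]
It suffices to show that the last map has torsion kernel and that $K_1(A[1/p])$ maps into $\mathcal K$.

b) Take $A=\Z\Gamma$. The kernel consists of classes of rank zero and is therefore torsion. For an invertible matrix over $\Z[1/p]\Gamma$ all determinants on finite quotients lie in $\pm p^\Z$, so its class is in $\mathcal K$.

c) Take $A=\Z_p\Gamma$ and let $k$ be one of the regular rings $\F_p,\Z_p,\Q_p$. By the Farrell--Jones conjecture and \cite{LS}, the assembly map for the family of finite subgroups is rationally bijective. For finite $H$ the negative $K$-groups of $kH$ vanish, cf.\ \cite{C}. Hence $K_0(k\Gamma)\otimes\Q$ is the colimit of the groups $K_0(kH)\otimes\Q$ over the orbit category of finite subgroups. Since $K_0(\Z_pH)=K_0(\F_pH)$, the map $K_0(\Z_p\Gamma)\to K_0(\F_p\Gamma)$ has torsion kernel. It factors over $K_0(\hZG)$, which gives the first condition.

By L\"uck's equivariant Chern character \cite{L1}, the space $K_1(\Q_p\Gamma)\otimes\Q$ is spanned by the images of the groups $K_1(\Q_pH)$ and $H_1(Z_\Gamma H;\Z)\otimes K_0(\Q_pH)$. Here $H$ runs over the finite cyclic subgroups and $Z_\Gamma H$ is the centralizer. For a matrix over $\Q_pH$ the sequence in \eqref{eq:det} is constant as soon as $H\cap\Gamma_n=\{e\}$. The classes of the second kind are generated by the units $\gamma\epsilon+1-\epsilon$ with $\gamma\in Z_\Gamma H$ and $\epsilon\in\Q_pH$ idempotent. These have finite order on every finite quotient, so the sequence is zero. This gives the second condition.
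\end{proof}

\begin{rem}
The condition $\varprojlim_iM_{p^i}=0$ cannot be omitted from Theorem \ref{t2}. Let $\Gamma$ be free on $x,y$ and let $M$ be the quotient of $\Z\Gamma$ by the left ideal generated by $1-px$ and $1-py$. After inverting $p$ and rescaling $x$ and $y$, this ideal becomes the augmentation ideal, so it is free of rank two. We have $pM=M$, but all the groups $H_1(\Gamma_n,M)$ are infinite.
\end{rem}

\begin{thebibliography}{BCG95}

\bibitem[BCG95]{BCG} G.~Besson, G.~Courtois and S.~Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. \textit{Geom. Funct. Anal.}, 5:731--799, 1995.

\bibitem[Br\"a10]{B} J.~Br\"auer. Entropies of algebraic $\Z^d$-actions and $K$-theory. Dissertation, M\"unster, 2010.

\bibitem[Car80]{C} D.~W. Carter. Localization in lower algebraic $K$-theory. \textit{Comm. Algebra}, 8:603--622, 1980.

\bibitem[Den09]{D1} C.~Deninger. $p$-adic entropy and a $p$-adic Fuglede--Kadison determinant. In \textit{Algebra, arithmetic, and geometry, Vol.~I}, Progr. Math. 269, pages 423--442. Birkh\"auser, 2009.

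\bibitem[Den18]{D2} C.~Deninger. $p$-adic limits of renormalized logarithmic Euler characteristics. arXiv:1801.02412, 2018.

\bibitem[Eck86]{E} B.~Eckmann. Cyclic homology of groups and the Bass conjecture. \textit{Comment. Math. Helv.}, 61:193--202, 1986.

\bibitem[FLS94]{FLS} V.~Franjou, J.~Lannes and L.~Schwartz. Autour de la cohomologie de Mac Lane des corps finis. \textit{Invent. Math.}, 115:513--538, 1994.

\bibitem[HL13]{HL} F.~R. Harvey and H.~B. Lawson. $p$-convexity, $p$-plurisubharmonicity and the Levi problem. \textit{Indiana Univ. Math. J.}, 62:149--169, 2013.

\bibitem[Ill83]{I} S.~Illman. The equivariant triangulation theorem for actions of compact Lie groups. \textit{Math. Ann.}, 262:487--501, 1983.

\bibitem[Lod98]{Lo} J.-L. Loday. \textit{Cyclic homology}. Springer, second edition, 1998.

\bibitem[L\"uc02]{L1} W.~L\"uck. Chern characters for proper equivariant homology theories and applications to $K$- and $L$-theory. \textit{J. reine angew. Math.}, 543:193--234, 2002.

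\bibitem[L\"uc25]{L2} W.~L\"uck. \textit{Isomorphism conjectures in $K$- and $L$-theory}. Springer, 2025.

\bibitem[LS16]{LS} W.~L\"uck and W.~Steimle. Splitting the relative assembly map, Nil-terms and involutions. \textit{Ann. $K$-Theory}, 1:339--377, 2016.

\bibitem[Oli88]{Ol} R.~Oliver. \textit{Whitehead groups of finite groups}. Cambridge University Press, 1988.

\bibitem[Ope26a]{O1} OpenAI. The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture. Preprint, github.com/openai/math, September 2026.

\bibitem[Ope26b]{O2} OpenAI. The $\ell^1$-Bass conjecture for discrete groups. Preprint, github.com/openai/math, October 2026.

\bibitem[Sha86]{S} J.-P. Sha. $p$-convex Riemannian manifolds. \textit{Invent. Math.}, 83:437--447, 1986.

\bibitem[Was69]{Wa} A.~G. Wasserman. Equivariant differential topology. \textit{Topology}, 8:127--150, 1969.

\bibitem[Wei13]{We} C.~A. Weibel. \textit{The $K$-book}. Graduate Studies in Mathematics 145. Amer. Math. Soc., 2013.

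\end{thebibliography}
\end{document}
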